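\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Condition}[Theorem]{Condition}
\newtheorem{Question}[Theorem]{Question}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Kh}{Kh}
\DeclareMathOperator{\Khr}{Khr}
\DeclareMathOperator{\HFK}{\widehat{HFK}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\tM}{\widetilde M}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}

\title{Khovanov homology detects the torus knots $T(2,2g+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
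We prove that Khovanov homology with $\bZ/2$-coefficients detects the torus knot $T(2,2g+1)$ for every $g$. We also classify the fibered strongly quasipositive knots whose Khovanov homology has the least rank allowed by the determinant. Both results follow from the ADE conjecture of Boileau, Boyer and Gordon, which we prove for knots. The main step constructs a taut foliation from a left order on the fundamental group.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K$ be a knot in $S^3$, and let $\Kh$ and $\Khr$ denote unreduced and reduced Khovanov homology \cite{Kh}. Over $\bZ/2$ the first consists of two shifted copies of the second \cite{Shu}. Evaluating the Jones polynomial at $-1$ therefore gives
\begin{equation}\label{eq_det}
\rank\Kh(K;\bZ/2)=2\rank\Khr(K;\bZ/2)\ge 2\det(K).
\end{equation}
Evaluation at $1$ gives the lower bound $2^n$ for a link with $n$ components. Xie and Zhang \cite{XZ} showed that only forests of unknots attain that bound.

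Their theorem is part of an effort to learn which links are determined by Khovanov homology. The following knots are known to be detected; see \cite{HKST} for a recent account.
\begin{enumerate}
\item The unknot, by Kronheimer and Mrowka \cite{KM}.
\item The trefoils, by Baldwin and Sivek \cite{BS1}.
\item The figure-eight knot, by Baldwin, Dowlin, Levine, Lidman and Sazdanovic \cite{BDLLS}.
\item The knots $T(2,\pm5)$, by Baldwin, Hu and Sivek \cite{BHS}.
\item The knot $5_2$ and its mirror, by Baldwin and Sivek \cite{BS2}.
\end{enumerate}
All of these have genus at most two, and the proofs depend on that.

\begin{Question}
Does Khovanov homology detect infinitely many knots? Does it detect every torus knot $T(2,2g+1)$?
\end{Question}

We answer both parts positively.

\begin{Theorem}\label{thm_main}
Let $g\ge1$ and let $K$ be an oriented link. If
$$\Kh(K;\bZ/2)\cong\Kh(T(2,2g+1);\bZ/2)$$
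as bigraded vector spaces, then $K$ is isotopic to $T(2,2g+1)$.
\end{Theorem}

The same then holds for the mirror images, and with $\bZ$-coefficients. We also determine when \eqref{eq_det} is an equality for fibered strongly quasipositive knots, a class that includes positive braid knots and positive L-space knots.

\begin{Theorem}\label{thm_rank}
A nontrivial fibered strongly quasipositive knot $K$ satisfies $\rank\Kh(K;\bZ/2)=2\det(K)$ if and only if it is a connected sum of positive torus knots $T(2,2g_i+1)$.
\end{Theorem}

Write $\Sigma_n(K)$ for the $n$-fold cyclic branched cover. Equality in \eqref{eq_det} makes $\Sigma_2(K)$ a Heegaard Floer L-space \cite{OS2}. Both theorems are deduced from the next one, which is the knot case of the ADE conjecture of Boileau, Boyer and Gordon \cite{BBG}.

\begin{Theorem}\label{thm_ADE}
Let $K$ be a prime fibered strongly quasipositive knot. If $\Sigma_n(K)$ is an L-space for some $n\ge2$, then $K$ is $T(2,2g+1)$, $T(3,4)$ or $T(3,5)$.
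\end{Theorem}

\begin{Corollary}
No cyclic branched cover $\Sigma_n(K)$, $n\ge 2$, of a hyperbolic L-space knot is an L-space.
\end{Corollary}
\begin{proof}
Up to mirroring, an L-space knot is fibered \cite{Ghi,Ni} and strongly quasipositive \cite{Hed}.
\end{proof}

Theorem \ref{thm_ADE} was known for torus knots \cite{GL} and satellites \cite{BGH1}. For hyperbolic $K$, Boyer, Gordon and Hu \cite{BGH2} proved that $\pi_1(\Sigma_n(K))$ is left-orderable. This reduced the problem to one implication of the L-space conjecture \cite{BGW,Juh}, and most of this paper is a proof of that implication.

\begin{Theorem}\label{thm_fol}
Let $M$ be a closed, connected, oriented, irreducible $3$-manifold whose fundamental group is nontrivial and left-orderable. Then $M$ has a co-oriented taut $C^0$ foliation.
\end{Theorem}

Boyer and Clay \cite{BC} proved this for graph manifolds, and Li \cite{Li} for Heegaard genus two. It is easy to get a foliation with saddle singularities from a left order; compare \cite{Dun,BHW}. The difficulty is to remove the singularities.

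Our method is as follows. We consider equivariant nested families of normal surfaces in the universal cover which minimize
$$\eps\cdot(\text{weight})-(\text{Euler characteristic}).$$
Such a family exists when $\eps$ is large, and one that remains minimal as $\eps\to0$ is a foliation. Section \ref{sec_order} bounds the complexity of these families, so only finitely many values of $\eps$ are critical. At a critical value the singular part of the family splits in two, and we raise one part until it is stopped by the other. Section \ref{sec_max} shows that the maximum of two minimal families is minimal. Section \ref{sec_exist} uses this, for all left orders at once, to show that nothing else can stop the motion. The results on knots are proved in Section \ref{sec_knots}.

The quantity being minimized is related to the taut normal surfaces of Tollefson and Wang \cite{TW} and to Scharlemann's generalized Thurston norm \cite{Sch}, and the regions between surfaces are treated like Gabai's sutured manifolds \cite{Gab}. The use of ordered families of minimizers and their maxima comes from Aubry--Mather theory; see \cite{CL}.

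\section{Height functions}\label{sec_height}

In Sections \ref{sec_height}--\ref{sec_exist}, $M$ is as in Theorem \ref{thm_fol} and $G=\pi_1(M)$. The group $G$ is infinite, so the universal cover $\tM$ is $\bR^3$. We refer to \cite{JT} for normal surfaces, normalization and regular exchange.

\subsection{The cost of a surface}
Fix a triangulation of $M$ with one vertex. Mark a center in each face and join it to the three corners by \emph{legs}. The edges and legs form a connected graph $\Gamma$, whose vertices we call \emph{nodes}. Give the edges and legs weights $w_1\in(1,2)$ that are linearly independent over $\bQ$. Lift all of this to $\tM$, keeping the same names.

Let $\eps>0$ and $w=\eps w_1$. For a compact surface $S$ transverse to $\Gamma$, let $w(S)$ be the total weight of $S\cap\Gamma$. The \emph{cost} of $S$ is
$$c(S)=w(S)-\chi(S).$$
The differences of $w$, $\chi$ and $c$ are also defined for two properly embedded surfaces which, outside a compact set, cobound a product in which $\Gamma$ is vertical. All formulas for noncompact surfaces are to be read as statements about such differences. If two regions $P,P'$ have transverse boundaries, then cutting and pasting gives
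\begin{equation}\label{eq_mod}
c(\partial(P\cup P'))+c(\partial(P\cap P'))=c(\partial P)+c(\partial P'),
\end{equation}
and the same holds for $w$ and for $\chi$.

A disk is \emph{light} if its weight is at most $1$. A closed connected surface in $\tM$ has $c\ge0$ unless it is a sphere. A sphere containing two non-light disks with disjoint interiors has $c>0$. There is a number $\rho=\rho(\eps)$ such that each point of a light disk in a normal surface is within $\rho$ normal disks of its boundary.

We draw each normal arc so that it crosses just one leg, the one leading to the corner that it cuts off. Any other position has larger weight. So when disjoint normal surfaces cut a tetrahedron into pieces, each piece either contains a node or is a \emph{prism} between two parallel normal disks.

\subsection{Level surfaces and slabs}
Let $\Omega$ be a linearly ordered set on which $G$ acts freely, preserving the order, with finitely many orbits. A \emph{cut} is an initial segment of $\Omega$. Each $\omega\in\Omega$ has a cut $\omega^-$ just below it and a cut $\omega^+$ just above it.

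\begin{Definition}
A \emph{height function} $f$ over $\Omega$ assigns equivariantly an element of $\Omega$ to each vertex of $\tM$, and to each edge a finite sequence in $\Omega$ that alternately rises and falls and joins the heights of the two ends. For a cut $\tau$, mark one point on the edge for each step of the sequence that crosses $\tau$. We require that for any finite set of cuts, the marked points in their natural order are the corners of disjoint normal surfaces $L_\tau$, and that no $L_\tau$ has a closed component.
\end{Definition}

The \emph{level surface} $L_\tau$ bounds the region $P_\tau$ where $f$ is above $\tau$. The \emph{slab} $N_\omega$ is the region between $L_{\omega^-}$ and $L_{\omega^+}$. When $\omega$ is understood we write $N$, $L_\pm$ and $P_\pm$, so that $P_+\subset P_-$. Each node lies in exactly one slab $N_\omega$, and $\omega$ is its \emph{height}. Since $G$ acts freely on $\Omega$, a slab contains at most one lift of each node of $M$.

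A prism of $N$ is a \emph{product prism} if it has one end on each of $L_+$ and $L_-$, and a \emph{fold} otherwise. The \emph{core} of $N$ is the union of the pieces that are not product prisms. It is compact, because $\omega$ is an entry on only finitely many edges. Each component of the core contains a node, since a component made of folds would be bounded by closed surfaces. The \emph{index} of $\omega$ is
$$\iota(\omega)=\chi(L_-)-\chi(L_+).$$

Suppose that $b(\Delta,\tau)$ is a $G$-invariant real function of a tetrahedron and a cut. Suppose that for each $\Delta$ it vanishes at the two extreme cuts, and is constant apart from finitely many jumps at elements of $\Omega$. Summing the jumps over the $G$-orbits of pairs $(\Delta,\omega)$ gives
\begin{equation}\label{eq_sum}
\sum_{\omega\in\Omega/G}\ \sum_{\Delta\subset\tM}\big(b(\Delta,\omega^+)-b(\Delta,\omega^-)\big)=0.
\end{equation}
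Both $w$ and $\chi$ are sums of contributions from tetrahedra. In particular,
\begin{equation}\label{eq_index}
\sum_{\omega\in\Omega/G}\iota(\omega)=0.
\end{equation}

\begin{Lemma}\label{lem_fol}
Suppose that one component of a slab $N$ contains a lift of every node, and that $N$ is homeomorphic to $L_+\times I$, compatibly with the product prisms outside a compact set. Then $M$ has a co-oriented taut foliation.
\end{Lemma}
\begin{proof}
All entries of $f$ lie in one orbit. Embed this ordered orbit equivariantly in $\bR$, using the dynamical realization of the corresponding left order. If $\alpha<\beta$ are consecutive among the entries on a tetrahedron, then all cuts between them give the same normal disks there. Replace each of these disks by its product with $[\alpha,\beta]$. Glue these stacks along faces using the real coordinate, to each other across product prisms, and to the cores. This reassembles $\tM$ equivariantly, with the complement of the cores foliated.

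After we thicken a compact part of its leaf, the core of $N$ lies in a connected compact product. Collapsing the $I$-fibers of this product and its translates gives a co-oriented foliation of $M$. Every leaf meets a maximal run of parallel normal disks. Such a run provides a positive transversal from a core to a core, whose ends lie on the same leaf in $M$. So every leaf meets a closed transversal.
\end{proof}

We prove Theorem \ref{thm_fol} by contradiction, and assume the following until the end of Section \ref{sec_exist}.

\begin{Condition}\label{cond}
$M$ has no co-oriented taut foliation.
\end{Condition}

\section{Minimal height functions}\label{sec_min}

A \emph{competitor} in a slab $N$ is a surface $S=\partial Q$ with $P_+\subset Q\subset P_-$, which has no closed components and is a level of the product structure outside a compact set. A closed surface in $N$ bounds a compact region of $\tM$, and that region lies in $N$. So if $\partial Q$ has closed components, deleting them leaves a competitor.

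\begin{Definition}
A slab is \emph{minimal} if $c(L_+)=c(L_-)\le c(S)$ for every competitor $S$. A competitor is then \emph{neutral} if equality holds. A height function is \emph{minimal} if all its slabs are.
\end{Definition}

These notions depend on $\eps$. They are preserved by reversing the order of $\Omega$, which exchanges $L_+$ and $L_-$.

For a competitor $S$, let $v(S)$ be the integer vector whose coordinate at an edge or leg $e$ of $M$ is the number of points of $S$ on lifts of $e$, minus that number for $L_+$. Let $X(S)$ be the set of nodes of $M$ that have a lift between $S$ and $L_+$.

\begin{Lemma}\label{lem_euler}
In a given slab, the coordinates of $v(S)$ are bounded below, and $\chi(S)-\chi(L_+)\le2b_2(N,L_+)$. A product $F\times I$ with $\Gamma$ vertical, where $F$ has no closed components, is minimal.
\end{Lemma}
\begin{proof}
The surface $S$ meets every arc of $\Gamma\cap N$ that joins $L_-$ to $L_+$. This bounds $v(S)$, and gives $v(S)\ge0$ in a product. If $A$ is the region between $S$ and $L_+$, then $\chi(S)-\chi(L_+)=2\chi(A,L_+)$. As $S$ has no closed components, $H_0(A,L_+)=0$ and $H_3(N,A)=0$. Hence $H_2(A,L_+)$ injects into $H_2(N,L_+)$, and the claims follow.
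\end{proof}

We will normalize competitors by the usual moves: compress along a disk missing $\Gamma$ and delete any closed component this creates, or isotope so as to lower the weight. The moves stay in $N$ because $L_\pm$ are normal, and they have compact support. They never raise $w$ or lower $\chi$, and a move that preserves $w$ preserves $X(S)$. If $S$ is neutral, no move changes $w$ or $\chi$. In that case the process is an isotopy, and $S$ has no \emph{returning arc}, that is, no arc in a face with both ends on the same edge.

If a normal competitor has $X(S)=\emptyset$, then the region between $S$ and $L_+$ consists of prisms. There are no closed components, so the two surfaces are normally parallel.

\begin{Lemma}\label{lem_nodes}
For each $\eps$ there is a partition $X=X_1\sqcup X_2$ of the nodes of $M$ such that every neutral competitor $S$ in a minimal slab satisfies the following.
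\begin{enumerate}
\item $X(S)$ is one of $\emptyset$, $X_1$, $X_2$, $X$.
\item If $\chi(S)=\chi(L_+)$, then $X(S)$ is $\emptyset$ or $X$.
\item If $X(S)=\emptyset$ then $S$ is parallel to $L_+$, and if $X(S)=X$ then $S$ is parallel to $L_-$.
\end{enumerate}
The nodes in a component of the core of a minimal slab project to $X_1$, $X_2$ or $X$.
\end{Lemma}
\begin{proof}
Neutrality says that $\eps\,w_1(v(S))$ is the integer $\chi(S)-\chi(L_+)$. The weights are independent over $\bQ$, so all such vectors $v(S)$ are integer multiples of one vector, and $v(S)=0$ if $\chi(S)=\chi(L_+)$. Modulo $2$, the vector $v(S)$ is the coboundary in $\Gamma$ of the indicator function of $X(S)$. Since $\Gamma$ is connected, this proves (1) and (2). Part (3) follows by normalizing.

Replacing $L_+$ by $L_-$ along one component of the core gives a competitor. The resulting changes of cost are nonnegative and add up to $c(L_-)-c(L_+)=0$. So each of these competitors is neutral, and (1) applies.
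\end{proof}

\begin{Lemma}\label{lem_disk}
Let $D$ be a properly embedded light disk in a minimal slab. Then $\partial D$ bounds a disk $E$ in $L_+\cup L_-$ with $w(E)\le w(D)$. If $w(E)=w(D)$, the ball bounded by $D\cup E$ contains no node.
\end{Lemma}
\begin{proof}
Say $\partial D\subset L_+$. Surgery on $L_+$ along $D$ changes the cost by $2w(D)-2\le0$. Suppose it creates no sphere. Deleting closed components then leaves a neutral competitor $S$, and only tori of weight zero can have been deleted. Thus $X(S)=\emptyset$ and $\chi(S)=\chi(L_+)+2$, contrary to Lemma \ref{lem_nodes}(3). So $E$ exists.

Replacing $E$ by $D$ gives a competitor $S$, hence $w(E)\le w(D)$. In the case of equality, $S$ is neutral and $X(S)$ is $\emptyset$ or $X$. If it is $X$, then $S$ is parallel to both $L_+$ and $L_-$, and Lemma \ref{lem_fol} contradicts Condition \ref{cond}.
\end{proof}

The conclusions of Lemma \ref{lem_disk} also hold for a disk lying in a union of product prisms, as one sees by projecting it vertically. When two surfaces meet transversely, a \emph{patch} is a disk in one of them that meets the other exactly in its boundary.

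\begin{Proposition}\label{prop_disk}
Let $f$ be minimal. Let $D\subset\tM$ be an embedded light disk, transverse to $L_\tau$, with $\partial D\subset L_\tau$. Then $\partial D$ bounds a disk in $L_\tau$ of weight at most $w(D)$.
\end{Proposition}
\begin{proof}
Finitely many cores come within $\rho+1$ tetrahedra of $D$. Let $\cL$ be the union of $L_\tau$ and the boundaries of their slabs, and make $D$ transverse to $\cL$. In this neighborhood of $D$, each complementary region of $\cL$ is part of a slab or a union of product prisms.

Consider a patch of least weight in $D$ or $\cL$. It is light. If it lies in $D$, then Lemma \ref{lem_disk} gives a disk in $\cL$ of no greater weight, which contains a patch. So we may take a least patch $E$ in $\cL$. If $\partial E=\partial D$, we are done. Otherwise $\partial E$ bounds a subdisk of $D$, which contains a patch and so has weight at least $w(E)$. Replace that subdisk by a parallel copy of $E$. This removes intersection curves, creates none, and does not raise the weight. The new disk stays within $\rho$ of the original curves. We conclude by induction on the number of curves.
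\end{proof}

\section{Changing the order}\label{sec_order}

This section shows that minimality depends on only finitely many comparisons in $\Omega$, and that cores have bounded size.

\begin{Lemma}\label{lem_product}
Suppose a slab is written as $N=W\cup(F\times I)$, where $F\times I$ lies outside the core and meets $W$ in a union $\cA$ of vertical annuli and strips missing $\Gamma$. Suppose that no essential circle in $\cA$ bounds a light disk in $W$ or in $F\times I$. If $c(S)\ge c(L_+)$ for all competitors that are level in $F\times I$, then the same holds for all competitors.
\end{Lemma}
\begin{proof}
Let $S$ be a competitor. Remove the circles of $S\cap\cA$ that are inessential in $\cA$ by surgery, deleting closed components. This does not raise the cost. Now $S$ meets each strip in one line and each annulus in an odd number of circles. Cut $S$ along $\cA$, and on each side of each annulus join all circles but one in pairs by annuli. We obtain surfaces in $W$ and in $F\times I$ with the same total cost as $S$. A sphere among their components contains two non-light disks, so closed components can be deleted without raising the cost. Apply the hypothesis in $W$ and Lemma \ref{lem_euler} in $F\times I$.
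\end{proof}

\begin{Proposition}\label{prop_local}
Fix $\eps$, a free $G$-set $\Omega$ with finitely many orbits, and an equivariant assignment of finite sequences in $\Omega$ to the edges. There is a finite set $\Lambda\subset\Omega$ with the following property. If two invariant orders on $\Omega$ agree on $\Lambda$, and the assignment is a minimal height function for one of them, then it is a minimal height function for the other, with the same node heights and indices.
\end{Proposition}
\begin{proof}
Take one $\omega$ from each orbit, and let $\Lambda$ consist of all entries within a large distance of the edges on which these elements occur. Normality is a condition on single tetrahedra, so it holds for the second order. The two slabs at $\omega$ agree in a large neighborhood of the core. A closed component of a level surface would enclose a compact component of some slab, bounded by just one of $L_\pm$. That would be a component of a core, which is the same for both orders. So there are no closed components.

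Let $W$ be the union of the core and the product prisms within $\rho+1$ steps of it, slightly thickened, together with the complementary components of the form (light disk)$\times I$. If $\Lambda$ is large enough, $W$ is the same for both orders. No essential circle of its frontier $\cA$ is parallel to the boundary of a light disk in $L_\pm$. Indeed, such a disk cannot reach the core, so an innermost one would have been added to $W$. By Lemma \ref{lem_disk} for the first order, no such circle bounds a light disk in $W$. By projection, none bounds a light disk outside $W$, for either order.

Take a competitor for the second order that is level outside $W$, and extend its part in $W$ by a level surface of the first slab. Any sphere so created has positive cost. Hence the inequality for the first order gives the inequality for this competitor, and Lemma \ref{lem_product} completes the proof.
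\end{proof}

\begin{Proposition}\label{prop_bound}
The number of pieces in the core of a slab of a minimal height function is bounded independently of $\eps$, $\Omega$ and $f$.
\end{Proposition}
\begin{proof}
The number of pieces containing nodes is bounded. After trimming near these pieces, the folds form $I$-bundles whose vertical boundary misses $\Gamma$; compare the parallelity bundle of \cite{Lac}. The total length of the boundary of their bases is bounded, since it runs along the pieces containing nodes. So it suffices to bound $w_1(Z)$ for a connected base $Z$, and we may assume $w(Z)>0$.

Say both ends of the fibers over $Z$ lie on $L_-$. Replace the horizontal boundary of the bundle by its $b$ vertical annuli. This changes the cost of $L_-$ by $2\chi(Z)-2w(Z)$. Suppose it creates $m$ spheres, of total weight $s$. Minimality gives
$$2w(Z)+s\le2\chi(Z)+2m.$$
Each sphere contains one of the annuli, and some annulus lies on a noncompact component. Hence $m\le b-1$. The right side is positive, so $Z$ is planar and $m=b-1$. Thus each of the two copies of $Z$ in $L_-$ extends to a disk by filling $b-1$ boundary curves, and the two disks have total weight $2w(Z)+s\le2$. Let $Z'$ be one of them that is light.

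The curve $\partial Z'$ has bounded length. Up to $G$ and isotopy in the complement of $\Gamma$, there are finitely many unknots of bounded length. Hence $\partial Z'$ bounds an embedded disk $D$ with $w_1(D)\le C$, for a uniform constant $C$. The disks $D$ and $Z'$ induce the same framing, so $D$ can be made transverse to $L_-$. If $\eps\le1/C$, then Proposition \ref{prop_disk} gives $w_1(Z')\le C$. If $\eps>1/C$, then $w_1(Z')\le1/\eps<C$.
\end{proof}

In the next lemma $G$ has a left order, and $G\times\{0,1\}$ is ordered lexicographically.

\begin{Lemma}\label{lem_split}
\begin{enumerate}
\item Let $f$ be minimal over $G$, with a normal neutral competitor $S$. Inserting the translates of $S$ as level surfaces gives a minimal height function over $G\times\{0,1\}$. Its upper slab has index $\chi(S)-\chi(L_+)$.
\item Let $f$ be minimal over $G\times\{0,1\}$. Forgetting the second coordinate gives a minimal height function over $G$.
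\end{enumerate}
\end{Lemma}
\begin{proof}
For (1), a competitor in either new slab is a competitor in the old one.

For (2), let $L=\partial P$ be the level surface between the two slabs being merged, and let $S=\partial Q$ be a competitor in their union. Suppose $S$ or $L$ has a light patch. By Lemma \ref{lem_disk}, a patch $E$ of least weight can be chosen in $L$. Surger $S$ along $E$ and delete closed components. If $\partial E$ bounds a disk in $S$, that disk has weight at least $w(E)$. Otherwise no sphere arises, and the surgery changes the cost by $2w(E)-2\le0$. In both cases the cost does not rise and there are fewer intersection curves.

So we may assume there are no light patches. Then every sphere in $\partial(Q\cap P)$ or $\partial(Q\cup P)$ has positive cost. These surfaces lie in the two minimal slabs, so each costs at least $c(L)$. By \eqref{eq_mod}, $c(S)\ge c(L)$.
\end{proof}

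\section{The maximum of two height functions}\label{sec_max}

This section proves the following result.

\begin{Proposition}\label{prop_max}
Let $f$ and $f'$ be minimal over $\Omega$, and suppose no orbit contains entries of both. Then there are minimal height functions $f\vee f'$ and $f\wedge f'$ which give each node the larger, respectively the smaller, of its two heights. Their entries are entries of $f$ or $f'$. If a slab of $f$ or $f'$ contains nodes and all of them keep their height $\omega$, then $\iota(\omega)$ is unchanged.
\end{Proposition}

We start from a \emph{reference position}. Choose equivariantly one point near the middle of each edge for each step of $f$ and each step of $f'$. Span these points by straight normal arcs and by normal disks, in general position, so that a disk of $f$ meets a disk of $f'$ only in arcs. Level surfaces of one function that share points are pushed slightly apart in their natural order. Two normal arcs cross at most once, so every arc of intersection in a tetrahedron joins two different faces.

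Call a closed curve of $L_\tau\cap L'_\sigma$ \emph{light} if it bounds a light disk in one of the two surfaces. By Proposition \ref{prop_disk}, it then bounds disks of equal weight in both.

\begin{Lemma}\label{lem_tight}
Light curves have diameter bounded in terms of $\eps$. If $\cL$ and $\cL'$ are finite unions of level surfaces of $f$ and $f'$, then a normal isotopy of $\cL'$ removes all light curves and keeps the other curves of intersection.
\end{Lemma}
\begin{proof}
Each step below has bounded support, so it suffices to treat the light curves meeting a compact set. Add to $\cL'$ the boundaries of all slabs whose cores come near these curves. Let $E\subset\cL$ be a light patch with boundary $\gamma$, and let $E'\subset\cL'$ be the disk of equal weight bounded by $\gamma$. The ball bounded by $E\cup E'$ meets $\cL'$ only in $E'$, and it contains no node by Lemma \ref{lem_disk}. Push $E'$ across this ball. This removes $\gamma$ and the curves inside $E'$, all of which are light, and creates no curves. The level surface $L'$ containing $E'$ becomes a neutral competitor $L''$.

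We claim that $L''$ is already normal. No normalization move can lower its cost. So any disk missing $\Gamma$ that meets $L''$ exactly in its boundary cuts off a disk of weight zero, and it is enough to exclude circles of $L''$ in faces. Such a circle would bound a disk in $L''$ missing the edges. Cut that disk along $\gamma$, take an outermost piece, and cut this piece along the faces. An outermost part gives an arc of $\gamma$ in one tetrahedron with both ends on the same face, which is impossible.

There is no node between $L'$ and $L''$, so the region between them consists of prisms and the isotopy is normal. In particular, no normal arc of $L''$ joins parts of two different normal arcs of $L'$. Hence each component of the intersection of $E$ with a normal arc contains a point on an edge. Since $E$ is light, $E$ and $E'$ have bounded diameter. Repeating the step proves both statements.
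\end{proof}

Call the resulting position \emph{tight}. Two normal arcs still cross at most once, so we may draw them straight. In tight position put
$$U_\tau=P_\tau\cup P'_\tau.$$
A point of $L_\tau$ or $L'_\tau$ changes sides of the other surface during the isotopy exactly when it is enclosed by an odd number of light curves. Hence the contribution of a tetrahedron to $c(\partial U_\tau)$ is determined by the reference position within a bounded distance.

\begin{proof}[Proof of Proposition \ref{prop_max}]
By reversing the order, it suffices to construct $f\vee f'$.

\emph{Step 1: neutrality.} Let $\omega$ be an entry of $f$, and write $P'=P'_{\omega^\pm}$ and $L'=\partial P'$. Put
$$Q_\omega=P_+\cup(P'\cap P_-),\qquad S_\omega=\partial Q_\omega.$$
Far from the core, $S_\omega$ is isotopic to a level of the slab without changing its weight. A sphere in $S_\omega$ contains two patches, and neither is light, so it has positive cost. Therefore \eqref{eq_mod}, applied to $U_{\omega^+}$ and $P_-$, gives
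\begin{equation}\label{eq_jump}
c(\partial U_{\omega^+})-c(\partial U_{\omega^-})=c(S_\omega)-c(L_-)\ge0.
\end{equation}
Define $Q_\omega$ and $S_\omega$ symmetrically for the entries of $f'$. By \eqref{eq_sum}, the left sides of \eqref{eq_jump} sum to zero over $\Omega/G$. So they all vanish. It follows that $S_\omega$ is a neutral competitor together with, possibly, some tori of weight zero. In particular it has no returning arc.

\emph{Step 2: normality.} Where an arc of $L_\tau$ crosses an arc of $L'_\tau$ in a face, the two arcs cut off a triangle with an edge. Call this triangle \emph{bad} if near the crossing it lies in both of $P_\tau,P'_\tau$ or in neither. If there are no bad triangles, then forming the union and the intersection is a regular exchange at every crossing, and $\partial U_\tau$ is normal.

Suppose a face contains a bad triangle. Only finitely many heights affect the picture in this face, and we put the corresponding surfaces in tight position together. Choose a bad triangle $T$ that is minimal under inclusion, over all $\tau$. Let $e$ be its edge, and suppose first that its apex lies outside both regions. Every arc of either family that enters $T$ runs from one of the other two sides to $e$. Hence, for any cut $\sigma$, every component of $T\setminus U_\sigma$ meets $e$: otherwise its corner nearest to $e$ would be the apex of a smaller bad triangle.

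Let $Y$ be the component of the complement of $U_\tau$ in the face that lies at the apex of $T$. Lower the cut until $Y$ is about to be covered, say on passing from $\omega^+$ to $\omega^-$. A component of $Y\setminus U_{\omega^+}$ then lies in the slab at $\omega$, and it meets $e$ and no other edge. Its frontier is a returning arc of $S_\omega$, contrary to Step 1. If the apex of $T$ lies in both regions, raise the cut instead and follow $P_\sigma\cap P'_\sigma$. This gives a returning arc of some $S_\omega$ in the same way.

\emph{Step 3: the height function.} The region $U_\tau$ has no compact component, since $P_\tau$ and $P'_\tau$ have none. If its complement had one, then lowering $\tau$ until this component is covered would give a closed normal surface in some $S_\omega$. This has positive weight, contrary to Step 1. So $\partial U_\tau$ has no closed components.

The regions $U_\tau$ are nested, and they change near a given edge at finitely many heights. So they define a finite sequence on each edge, and the resulting slabs have compact cores. These sequences do not depend on the choices made, and are therefore equivariant. To see this, note that a finite disjoint union of normal surfaces is determined by its numbers of points on the edges. Only the order of parallel components could be in doubt. Parallel components have the same co-orientation, since otherwise they would enclose a noncompact component of a core. So their order is fixed by the nesting.

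This defines $f\vee f'$. Our isotopies cross no nodes, so the node heights are as stated. If all nodes of $N_\omega$ keep their height, then $X(S_\omega)=\emptyset$ and $\chi(S_\omega)=\chi(L_+)$. The equality in \eqref{eq_jump}, for $\chi$ in place of $c$, shows that $\iota(\omega)$ is unchanged.

\emph{Step 4: minimality.} Let $\omega$ be an entry of $f$, say. The surface $L_-$ cuts the slab of $f\vee f'$ into a part $W\subset P_-$ and a product over $L'\setminus P_-$. The two parts meet along $(L_-\cap L')\times I$. No circle of $L_-\cap L'$ bounds a light disk on either side, by tightness and Proposition \ref{prop_disk}. By Lemma \ref{lem_product}, we need only consider competitors $\partial Q$ with $Q\cup P_-=U_{\omega^-}$. For these, \eqref{eq_mod} gives
$$c(\partial Q)-c(\partial U_{\omega^-})=c(\partial(Q\cap P_-))-c(L_-).$$
The surface $\partial(Q\cap P_-)$ lies in the slab of $f$. Each sphere in it contains two disks bounded by circles of $L_-\cap L'$, so it has positive cost. Hence the right side is nonnegative. Together with the vanishing of \eqref{eq_jump}, this proves minimality.
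\end{proof}

\section{The existence of taut foliations}\label{sec_exist}

Call $\eps$ \emph{admissible} if, for every left order on $G$ and every node $x$ of $\tM$, there is a minimal height function over $G$ in which $x$ has height $1\in G$. For a height function over $G$ we have $\chi(L_+)=\chi(L_-)$ and $w(L_+)=w(L_-)$, by \eqref{eq_sum}.

\begin{Lemma}\label{lem_start}
Every sufficiently large $\eps$ is admissible.
\end{Lemma}
\begin{proof}
Give a base vertex a height $h\in G$, extend equivariantly, and use one step on each edge, or none if its ends coincide. Every vertex has a higher and a lower neighbor, so no level surface has a closed component. A face center has the median of the heights of the corners. The median of three increasing bijections of $G$ is a bijection, so we can choose $h$ to give $x$ height $1$.

Send a flow of size $w_1$ upward along each edge or leg whose ends have different heights. The remaining legs can be given invariant flows, smaller than their weights, so that the flow is conserved at each center. It is then conserved at the only vertex of $M$. The weight of $L_+$ equals its flux, so $w_1(v(S))\ge0$ for every competitor $S$.

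If $w_1(v(S))=0$, then $v(S)=0$, so $X(S)$ is $\emptyset$ or $X$. Normalizing shows that $\chi(S)\le\chi(L_+)$. Otherwise, Lemma \ref{lem_euler} bounds $w_1(v(S))$ away from zero and bounds $\chi(S)-\chi(L_+)$ above. These bounds are uniform, because the cores have no folds. So the function is minimal for large $\eps$.
\end{proof}

Call a minimal height function over $G$ \emph{stable} if no neutral competitor has $\chi(S)>\chi(L_+)$.

\begin{Proposition}\label{prop_stable}
If $\eps$ is admissible, then for every left order and every node $x$ there is a stable minimal height function over $G$ in which $x$ has height $1$.
\end{Proposition}
\begin{proof}
Take a minimal function with $x$ at height $1$, and suppose it is not stable. Split it by Lemma \ref{lem_split}(1), so that the upper slab has positive index. By Lemma \ref{lem_nodes}, the two slabs contain the nodes $X_1$ and $X_2$, in some order. Number these sets so that $x$ projects into $X_1$, and fix a node $y$ projecting into $X_2$. After reversing the order if necessary, the slab containing $y$ has positive index.

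Consider invariant orders on $G\sqcup G\omega$ extending the given order on $G$. Call a minimal height function over such a set \emph{positive} if $x$ has height $1$, $y$ has height $\omega$, and $\iota(\omega)>0$. Its \emph{position} is the cut $\{a\in G:a<\omega\}$ of $G$. We have just found a positive function.

In a positive function the cores at $1$ and $\omega$ are connected, by Lemma \ref{lem_nodes}. They contain $x$ and $y$, and have bounded size by Proposition \ref{prop_bound}. So only finitely many assignments of sequences occur. Let $t$ be the union of all positions. Choose positive functions with the same sequences whose positions are nondecreasing with union $t$, and pass to a subsequence along which every comparison in $G\sqcup G\omega$ stabilizes. By Proposition \ref{prop_local}, the limit order $<$ carries a positive function $f$ with position $t$. There are three cases.

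\emph{Case 1: $t=G$.} Then all of $G\omega$ lies above $G$. The level surface between the two orbits is $G$-invariant, and covers a closed surface in $M$. Summing jumps as in \eqref{eq_sum}, over the upper orbit only, shows that this surface has Euler characteristic $\iota(\omega)>0$. So it has a sphere component. The sphere lifts to a closed component of a level surface, which is impossible.

\emph{Case 2: $G\setminus t$ is nonempty and has no least element.} For $h\in G\setminus t$, let $<_h$ be the invariant order with $\omega$ immediately above $h$. Let $h$ decrease to the cut $t$, along a sequence for which these orders converge. The limit $<^0$ also places $\omega$ at the cut $t$. It can differ from $<$ only in how it compares $a\omega$ and $b\omega$ when $at=bt$.

Form the $G$-set
$$\Omega=G\sqcup G'\sqcup G\omega_-\sqcup G\omega_0\sqcup G\omega_+,$$
and order it as follows. The set $G'$ is a copy of $G$, with $a'$ immediately above $a$. Each $a\omega_i$ is placed at the cut $at$. Elements at the same cut are ordered first by $i$, with $-<0<+$. For equal $i$ they are ordered by $<$ if $i=\pm$, and by $<^0$ if $i=0$. This order is invariant.

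There is a copy $f_-$ of $f$ over $G\sqcup G\omega_-$ and a copy $f_+$ over $G'\sqcup G\omega_+$. The order on $G\omega_0$ is a left order on $G$. By admissibility, there is a minimal function $f_0$ over $G\omega_0$ in which $y$ has height $\omega_0$. By Proposition \ref{prop_max},
$$\hat f=(f_-\vee f_0)\wedge f_+$$
is minimal. It gives $y$ the height $\omega_0$, gives $x$ the height $1$ or $1'$, and gives every node over $X_1$ a height in $G\sqcup G'$. By Lemma \ref{lem_nodes}, its entries lie in just two orbits, one for $X_1$ and one for $X_2$. The slab of $\hat f$ containing $x$ has the same index as in $f$, which is negative. So $\iota(\omega_0)>0$ by \eqref{eq_index}.

Thus $\hat f$ is a positive function for $<^0$. By Proposition \ref{prop_local}, it is a positive function for some $<_h$. Its position then contains $h\notin t$, a contradiction.

\emph{Case 3: $G\setminus t$ has a least element $h$.} Then $\omega$ is immediately below $h$. Lemma \ref{lem_split}(2) merges the two slabs into a minimal function over $G$, with $x$ at height $1$. We claim that it is stable.

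Otherwise, split it again to get a function $f'$ whose upper slab has positive index. If that slab contains $X_2$, then $f'$ is positive and its position contains $h$, a contradiction. So the lower slab of $f'$ contains $X_2$, and it has negative index. Regard $f$ as a function over $G\times\{0,3\}$ and $f'$ as a function over $G\times\{1,2\}$, inside $G\times\{0,1,2,3\}$. In $f\vee f'$ the nodes $X_1$ keep their heights from $f$, and the nodes $X_2$ keep theirs from $f'$. Both slabs then have negative index, contrary to \eqref{eq_index}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_fol}]
Call $\eps$ \emph{critical} if some height function that is minimal for $\eps$ has a slab of nonzero index. For such a slab,
$$\eps\,\big(w_1(L_-)-w_1(L_+)\big)=\chi(L_-)-\chi(L_+).$$
By Proposition \ref{prop_bound}, there are finitely many critical values.

Let $f$ be stable for $\eps$. For competitors with $\chi(S)>\chi(L_+)$, consider the ratio
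$$\big(\chi(S)-\chi(L_+)\big)/w_1(v(S))\in(0,\eps).$$
If there are no such competitors, then $f$ is minimal for all smaller parameters. Otherwise the ratio attains a maximum $\eps'<\eps$, by Lemma \ref{lem_euler}. Then $f$ is minimal throughout $[\eps',\eps]$, and $\eps'$ is critical by Lemma \ref{lem_split}(1).

By Proposition \ref{prop_stable}, admissibility therefore passes from $\eps$ to the next smaller critical value. Starting from Lemma \ref{lem_start}, after finitely many steps we obtain a function $f$ over $G$ that is minimal for all small $\eps$.

Any given disk is light for small $\eps$. By Proposition \ref{prop_disk} and the loop theorem, all components of the level surfaces of $f$ are planes. Each component of the core gives a competitor that is neutral for all small $\eps$, so by Lemma \ref{lem_nodes}(2) the core is connected and contains a lift of every node.

Take a plane of $L_\pm$ that meets the core, and a large circle in it, outside which the slab is a product. The vertical annulus over this circle is capped off by disks in $L_+$ and $L_-$. The resulting sphere bounds a ball in $N$ containing the core. So $N$ is a product, and Lemma \ref{lem_fol} contradicts Condition \ref{cond}.
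\end{proof}

\section{Branched covers and Khovanov homology}\label{sec_knots}

We use three results on branched covers, valid for every $n\ge2$.
\begin{itemize}
\item[(a)] If $K$ is a hyperbolic fibered strongly quasipositive knot, then $\pi_1(\Sigma_n(K))$ is left-orderable \cite{BGH2}.
\item[(b)] If $K$ is a prime satellite knot, then $\Sigma_n(K)$ is not an L-space \cite{BGH1}.
\item[(c)] For a nontrivial torus knot, $\Sigma_n(T(p,q))$ is an L-space only if $1/p+1/q+1/n>1$ \cite{GL}.
\end{itemize}
A manifold with a co-oriented taut $C^0$ foliation is not an L-space \cite{OS1,Cal,Bow,KR}.

\begin{proof}[Proof of Theorem \ref{thm_ADE}]
Since $K$ is prime, $\Sigma_n(K)$ is irreducible by the equivariant sphere theorem. If $K$ were hyperbolic, then (a) and Theorem \ref{thm_fol} would give a co-oriented taut foliation on $\Sigma_n(K)$. By (b), $K$ is not a satellite. So it is a positive torus knot, and (c) leaves the knots listed.
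\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_rank}]
The spectral sequence of \cite{OS2} gives
$$\det(K)\le\rank\widehat{\mathrm{HF}}(\Sigma_2(K);\bZ/2)\le\rank\Khr(K;\bZ/2).$$
So equality in \eqref{eq_det} makes $\Sigma_2(K)$ an L-space. Both $\det$ and $\rank\Khr$ are multiplicative under connected sum, so equality holds for $K$ exactly when it holds for each prime summand. A fibered knot is strongly quasipositive exactly when its invariant $\tau$ equals its genus \cite{Hed}. Hence the summands are fibered and strongly quasipositive, and Theorem \ref{thm_ADE} applies to them. Equality holds for $T(2,2g+1)$. It fails for $T(3,4)$ and $T(3,5)$, whose reduced ranks are $5$ and $7$ and whose determinants are $3$ and $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
The link $K$ has the Jones polynomial of $T(2,2g+1)$. So it is a knot of determinant $2g+1$, and its symmetrized Alexander polynomial satisfies
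$$\tfrac12\Delta_K''(1)=-\tfrac16V_K''(1)=\tfrac12g(g+1).$$
The group $\Khr(K;\bZ/2)$ has rank $2g+1$ and lies in one $\delta$-grading. Hence $\Sigma_2(K)$ is an L-space, and $\Khr(K;\bQ)$ has the same rank and also lies in one $\delta$-grading.

As in \cite{BHS}, we pass to knot Floer homology. Dowlin's spectral sequence \cite{Dow} runs from $\Khr(K;\bQ)$ to $\HFK$ of the mirror and respects the relative $\delta$-grading. So $\HFK(K;\bQ)$ has rank $2g+1$ and is thin. Nahm's spectral sequence \cite{Nahm} gives $\rank\HFK(K;\bZ/2)\le\rank\Khr(K;\bZ/2)$. By the universal coefficient theorem, $\HFK(K;\bZ/2)$ is also thin of rank $2g+1$.

By \cite[Lemma 7]{Pet}, the knot Floer complex of a thin knot is the sum of some number $b$ of unit squares and the staircase of $T(2,2k+1)$ or its mirror, where $k=|\tau(K)|$. Each square has four generators and contributes a term $\pm t^j(t-2+t^{-1})$ to $\Delta_K$. Thus $b=(g-k)/2$, and
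$$\tfrac12g(g+1)\le\tfrac12k(k+1)+\tfrac12(g-k).$$
This says that $g^2\le k^2$. So $k=g$ and $b=0$.

It follows that $\HFK(K)$ has rank one in each Alexander grading from $-g$ to $g$ and vanishes elsewhere. Therefore $K$ has genus $g$ \cite{OS1} and is fibered \cite{Ghi,Ni}, and it or its mirror is strongly quasipositive \cite{Hed}. A nontrivial fibered knot has a nonzero next-to-top group \cite{BV}, so the K\"unneth formula shows that $K$ is prime. By Theorem \ref{thm_ADE}, $K$ is a torus knot from the list there, up to mirroring. Its Alexander polynomial makes it $T(2,\pm(2g+1))$, and its Jones polynomial fixes the sign.
\end{proof}

\end{document}
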